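\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{thm*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Oi}{O_\infty}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[CR compactification at every exponential rate]{Strictly pseudoconvex compactification of asymptotically locally complex hyperbolic manifolds at every exponential rate}
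\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a complete K\"ahler manifold with an essential subset, whose curvature tensor approaches that of the complex hyperbolic space at a rate $e^{-ar}$.
For every $a>0$, and with no assumption on the derivatives of the curvature, we compactify it by a strictly pseudoconvex CR manifold, and we embed a neighbourhood of the boundary in some $\C^d$ by bounded holomorphic functions.
Earlier results required $a>1$ and the decay of $\nabla R$.
The boundary structure is constructed for almost Hermitian manifolds as soon as the rate is integrable, and this condition is optimal.
The method also produces bounded holomorphic functions on simply connected complete K\"ahler manifolds whose holomorphic sectional curvature is close to $-1$.
\end{abstract}

\maketitle

\section{Introduction}

A complete metric on a complex domain places the boundary at infinity, where it leaves a trace on the curvature.
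The basic example is the ball with the complex hyperbolic metric.
Its curvature tensor $R^0$ has constant holomorphic sectional curvature $-1$, and its sphere at infinity is a strictly pseudoconvex CR manifold.
More generally, let $\theta$ be a contact form on a compact manifold $N$, with Reeb field $\xi$, and let $J_H$ be an almost complex structure on $H=\ker\theta$ such that $\gamma=d\theta(\cdot,J_H\cdot)$ is symmetric and positive definite.
These data define an almost Hermitian structure on $\R\times N$ by
\begin{equation}\label{eq:model}
g_\infty=dt^2+e^{2t}\theta\otimes\theta+e^t\gamma,\qquad J_\infty\partial_t=e^{-t}\xi,\qquad J_\infty|_H=J_H,
\end{equation}
where $\gamma(\xi,\cdot)=0$.
If $J_H$ is smooth, the curvature of $g_\infty$ approaches $R^0$ as $t\to+\infty$.
We are interested in the reverse problem: to recover such a boundary, and the holomorphic functions which should come with it, from the curvature alone.

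In the real hyperbolic setting, this problem goes back to M.~\textsc{Anderson} and R.~\textsc{Schoen} \cite{AS}.
It was studied by E.~\textsc{Bahuaud}, T.~\textsc{Marsh} and R.~\textsc{Gicquaud} \cite{BM,BG} for manifolds having a convex core, called an \emph{essential subset}, and R.~\textsc{Gicquaud} \cite{Gi} later removed the assumptions on the derivatives of the curvature.
In the K\"ahler setting, J.~\textsc{Bland} \cite{Bl1,Bl2} obtained CR boundaries, bounded holomorphic functions and bounded embeddings under strong asymptotic conditions, expressed in compactified coordinates.

The closest results to ours are due to A.~\textsc{Pinoy}.
Let $r$ be the distance to the essential subset.
In \cite{P1}, he constructs a strictly pseudoconvex CR boundary of class $\mathcal C^1$ for K\"ahler manifolds such that $R-R^0$ and $\nabla R$ are $O(e^{-ar})$ with $a>\frac32$.
In \cite{P2}, he reaches $a>1$ and treats almost Hermitian manifolds, assuming the same decay for $\nabla J$ and $\nabla^2J$.
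These rates leave out some very simple examples.
For instance, if $N$ is the unit circle bundle of a negative line bundle over a non-flat compact K\"ahler manifold, then \eqref{eq:model} is K\"ahler and $|R-R^0|$ has exact order $e^{-t}$.

In this paper, we treat every positive rate and make no assumption on $\nabla R$ or $\nabla^2J$.
All manifolds $M$ are smooth, complete, non-compact, and of real dimension $2n+2\geqslant4$.
As in \cite{P1,P2}, there is a sign condition on the curvature outside the essential subset; we include it in the definition (see section \ref{sec:prelim}).
We write $\Gamma^{\nu}$ for the anisotropic H\"older classes of \textsc{Folland} and \textsc{Stein}.
Our first result constructs the boundary.

\begin{thmx}\label{thm:A}
Let $(M,g,J)$ be an almost Hermitian manifold with an essential subset $K$.
Assume that $|R-R^0|+|\nabla J|\leqslant\eps(r)$, where $\eps$ is non-increasing and integrable on $\R_+$.
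Then $N=\partial K$ carries a smooth contact form $\theta$ and a continuous almost complex structure $J_H$ on $H=\ker\theta$, with $d\theta(\cdot,J_H\cdot)$ symmetric and positive definite, and a neighbourhood of infinity in $M$ is diffeomorphic to $[T,+\infty)\times N$ in such a way that $t-r$ is bounded and
\[
|g-g_\infty|_g+|J-J_\infty|_g\longrightarrow0\quad\text{as }t\to+\infty.
\]
If $\eps(r)=Ce^{-ar}$ with $a>0$ and $2a\notin\mathbb N$, then $J_H$ is of class $\Gamma^{2a}$ and of class $\mathcal C^{a}$, and the above error is $O(e^{-\min\{a,1/2\}t})$.
\end{thmx}

We write $\overline M=M\cup N$ for the compactification obtained by adding $\{t=+\infty\}$.
The restriction $2a\notin\mathbb N$ is harmless, since $a$ can always be decreased.
When $a>\frac12$, the structure $J_H$ is differentiable along $H$, and we can prove the following.

\begin{thmx}\label{thm:B}
If $a>\frac12$ in Theorem \ref{thm:A}, then $J_H$ is integrable.
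In particular, if $a>1$, then $(N,H,J_H)$ is a strictly pseudoconvex CR manifold of class $\mathcal C^1$.
\end{thmx}

For almost Hermitian manifolds, both the integrability of $\eps$ and the threshold $\frac12$ are sharp (Proposition \ref{prop:sharp}).
For K\"ahler manifolds, we go below $\frac12$ by constructing holomorphic functions.
The first step needs no decay rate at all.

\begin{thmx}\label{thm:C}
There exists $\eps_n>0$ such that the following holds.
Let $(M,g,J)$ be a K\"ahler manifold, and assume either that
\begin{enumerate}
\item $M$ is simply connected and $|R-R^0|\leqslant\eps_n$ everywhere, or that
\item $M$ has an essential subset and $|R-R^0|\to0$ at infinity.
\end{enumerate}
Then every holomorphic function on $M$ is a locally uniform limit of bounded holomorphic functions.
In case (1), bounded holomorphic functions therefore separate points and give local coordinates at every point.
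\end{thmx}

This is related to a question of H.~\textsc{Wu} \cite{Wu} on negatively curved K\"ahler manifolds.
A recent preprint \cite{OA} gives a negatively pinched, contractible K\"ahler threefold which is not biholomorphic to a bounded domain.
The preprint \cite{CS} announces the existence of non-constant bounded holomorphic functions for arbitrary negative pinching in complex dimension at least $3$; we do not use it.

With an exponential rate, the bounded functions can be controlled up to the boundary.
This is our main result.
It is stated for $a<\frac12$, and thus applies to every positive rate.

\begin{thmx}\label{thm:D}
Let $(M,g,J)$ be a K\"ahler manifold with an essential subset, such that $|R-R^0|=O(e^{-ar})$ for some $a\in(0,\frac12)$.
Then there exists a continuous map $\mathbf F\colon\overline M\to\C^d$, holomorphic on $M$, with the following properties.
\begin{enumerate}
\item It maps a neighbourhood of $N$ homeomorphically onto a submanifold with boundary of class $\mathcal C^{1,a}$, biholomorphically in the interior.
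\item It is a CR embedding of $(N,H,J_H)$: the map $\mathbf F|_N$ is differentiable along $H$, and its differential is injective and complex linear on $(H,J_H)$.
\item The boundary is strictly pseudoconvex: each $q\in N$ is the centre of coordinates $(Z,W)\in\C^n\times\C$, holomorphic on $M$ and continuous up to $N$, in which $M$ is given by $\im W>\Lambda(Z,\re W)$, with $\Lambda\in\mathcal C^{1,a}$ and
\[
\Lambda(Z,u)=|Z|^2+O\big((|Z|^2+|u|)^{1+a}\big).
\]
\end{enumerate}
If $M$ is Stein, for instance if it is simply connected and non-positively curved, then $\mathbf F$ can be chosen to be an embedding of the whole of $\overline M$.
\end{thmx}

Let us point out what we do not prove.
Our identification of the end is not the normal exponential map used in \cite{P1,P2}, and we do not compare the two.
We do not show that the H\"older exponents are optimal, and we do not improve the regularity of $\mathbf F$ when $a\geqslant\frac12$.

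Several classical ideas enter the proofs.
The boundary structure comes from an approximate version of the hyperbolic Gauss map of C.~\textsc{Epstein} \cite{Ep}, made stationary by the stability argument of J.~\textsc{Gray} \cite{Gr}.
Holomorphic functions are obtained by repeatedly pushing a given function inwards, as in approximation theorems on strictly pseudoconvex domains.
We combine this with an extrapolation of high order, which makes the error small enough to be corrected by $L^2$ estimates.
The boundary regularity then follows from an iteration in the manner of Campanato.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes the notations.
In section \ref{sec:ALCH}, we replace $(g,J)$ by a nearby structure whose derivatives are all controlled.
Theorems \ref{thm:A} and \ref{thm:B} are proven in section \ref{sec:contact}, Theorem \ref{thm:C} in section \ref{sec:bounded}, and Theorem \ref{thm:D} in section \ref{sec:embedding}.
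Section \ref{sec:sharp} contains the examples.
Two curvature computations are postponed to Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We set $\omega=g(J\cdot,\cdot)$ and $R(Y,Y')=[\nabla_Y,\nabla_{Y'}]-\nabla_{[Y,Y']}$, which is the opposite of the convention in \cite{P1}.
Then
\begin{multline*}
R^0(Y,Y')T=-\tfrac14\big(g(Y',T)Y-g(Y,T)Y'\\+g(JY',T)JY-g(JY,T)JY'+2g(Y,JY')JT\big).
\end{multline*}
An \emph{essential subset} is a compact domain $K$ with smooth convex boundary, such that the sectional curvature is non-positive outside $K$ and the outward normal exponential map is a diffeomorphism from $\R_+\times\partial K$ onto $\overline{M\setminus K}$.
We set $r=\dist(\cdot,K)$.

Let $t$ be a function with $|dt|=1$, for instance $t=r$.
We write $X=\nabla t$, $S=\nabla X$ and $\alpha=g(\cdot,JX)$.
Let $\pi$ be the orthogonal projection onto $\{X,JX\}^\perp$, and let $S_0=\frac12\pi+\alpha\otimes JX$.
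Since $R^0(\cdot,X)X=-S_0^2$, the Riccati equation reads
\begin{equation}\label{eq:riccati}
\nabla_XS=S_0^2-S^2-(R-R^0)(\cdot,X)X.
\end{equation}
We have $S^2-S_0^2=S(S-S_0)+(S-S_0)S_0$, and $S_0\geqslant\frac12$ on $X^\perp$.
Hence, if $S\geqslant0$, the Hilbert--Schmidt norm satisfies, almost everywhere along the integral curves of $X$,
\begin{equation}\label{eq:SS0}
X|S-S_0|\leqslant-\tfrac12|S-S_0|+C\big(|R-R^0|+|\nabla J|\big).
\end{equation}

\begin{lemma}\label{lem:inj}
Assume that $M$ has an essential subset and that $|R-R^0|\to0$.
Outside a compact set, $\frac13(g-dr^2)\leqslant\nabla^2r\leqslant2g$, and the injectivity radius is at least $3$.
\end{lemma}

\begin{proof}
By Riccati comparison, $\nabla^2r\geqslant0$ outside $K$.
Far from $K$, the sectional curvature lies in $[-2,-\frac15]$, and the same comparison gives the first claim on some set $\{r\geqslant r_1\}$.

Suppose that the injectivity radius is less than $3$ at a point $x$ with $r(x)$ very large.
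There is then a geodesic loop $c$ at $x$ of length less than $6$.
For $s\geqslant r_2=r_1+7$, let $c_s$ be its image under the $1$-Lipschitz map $(r,q)\mapsto(\min\{r,s\},q)$.
The map $\exp_{c_s(0)}$ is non-singular on the ball of radius $6$, so that $c_s$ lifts to a path starting from the origin.
The set of $s$ for which this lift is closed is both open and closed.
It contains $r_2$, because $c_{r_2}$ has length $O(e^{-r(x)/3})$ and lies in a fixed compact set.
But for $s$ large, $c_s=c$ lifts to a segment.
This is a contradiction.
\end{proof}

\subsection{Contact and CR manifolds}
Let $(N,\theta)$ be a compact contact manifold.
Sections of $H=\ker\theta$ are called \emph{horizontal}.
Let $d_N$ be the minimum of $1$ and of a Carnot--Carath\'eodory distance.
For $\nu\notin\mathbb N$, a function is of class $\Gamma^\nu$ if its horizontal derivatives of order at most $\lfloor\nu\rfloor$ exist and are $(\nu-\lfloor\nu\rfloor)$-H\"older for $d_N$, see \cite{FS}.
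An almost complex structure on $H$ with continuous horizontal derivatives is \emph{integrable} if its $(-i)$-eigenbundle $H^{0,1}$ is stable under brackets.

\begin{lemma}\label{lem:LP}
Let $a>0$ with $2a\notin\mathbb N$.
Let $F$ be a smooth function on $[t_0,+\infty)\times N$ such that $V_1\cdots V_k\partial_tF=O(e^{(k/2-a)t})$ for all $k\geqslant0$ and all smooth horizontal fields $V_i$.
Then $F(t,\cdot)$ converges uniformly, with its horizontal derivatives of order less than $2a$, to a function of class $\Gamma^{2a}$ and $\mathcal C^a$.
\end{lemma}

\begin{proof}
The convergence follows by integration.
Let $k=\lfloor2a\rfloor$.
Between two points at distance $d$, the limit of $V_1\cdots V_kF$ varies by at most
\[
Cd+C\int_{t_0}^\infty\min\{1,de^{t/2}\}e^{(k/2-a)t}\,dt\leqslant Cd^{2a-k}.
\]
Horizontal fields and their brackets span $TN$.
Hence ordinary derivatives of order $k$ of $\partial_tF$ are $O(e^{(k-a)t})$, and the same argument gives the class $\mathcal C^a$.
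\end{proof}

Our model for the complex hyperbolic space is the Siegel domain
\[
\mathcal U=\{(z,w)\in\C^n\times\C\mid\varrho=\im w-|z|^2>0\}.
\]
Its structure $(g_0,J_0)$ is given by \eqref{eq:model}, with $e^{-t}=\varrho$, $z=x+iy$, $u=\re w$ and $\theta_0=du+2\sum(x_jdy_j-y_jdx_j)$.
For $\zeta=(z,w)$, we set $\|\zeta\|=(|z|^2+|w|)^{1/2}$.
Degrees of polynomials are weighted: $z_j$ has degree $1$ and $w$ has degree $2$.

\subsection{Some analysis results}
We use the two following theorems.

\begin{thm*}[\textsc{H\"ormander}, \textsc{Demailly} \cite{Ho,De}]
Let $(M,\omega)$ be a complete K\"ahler manifold, and let $\Phi$ be a quasi-plurisubharmonic function with $i\partial\db\Phi+\mathrm{Ric}\geqslant\kappa\omega$, $\kappa>0$.
For every $\db$-closed $(0,1)$-form $\beta\in L^2(e^{-\Phi})$, the solution of $\db u=\beta$ of minimal norm exists and satisfies $\int|u|^2e^{-\Phi}\leqslant C_n\kappa^{-1}\int|\beta|^2e^{-\Phi}$.
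\end{thm*}

\begin{thm*}[\textsc{Col\c{t}oiu}, \textsc{Mihalache} \cite{CM}]
Let $M$ be a complex manifold with a smooth exhaustion function which is strictly plurisubharmonic outside a compact set.
Then $M$ carries a strongly plurisubharmonic function with values in $[-\infty,+\infty)$, which equals $-\infty$ exactly on the (compact) exceptional set and is smooth elsewhere.
\end{thm*}

We also use two local estimates on K\"ahler manifolds with bounded curvature and injectivity radius bounded below.
On a ball $B$ of fixed radius centred at $y$,
\begin{equation}\label{eq:local}
|df(y)|\leqslant C\sup_B|f|\quad\text{if }\db f=0,\qquad|u(y)|\leqslant C\big(\|u\|_{L^2(B)}+\sup_B|\db u|\big).
\end{equation}
The first is the gradient estimate of \cite{CY}.
The second is Moser's estimate for $\Delta u=-2\db^*\db u$.

\begin{lemma}\label{lem:cauchy}
Let $F$ be of class $\mathcal C^1$ on the closed unit polydisc.
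There is a holomorphic function $F_0$ on the polydisc of radius $\frac12$ with $|F_0|\leqslant C\sup|F|$ and $|F-F_0|\leqslant C\sup|\db F|$.
In one variable, if $p\geqslant1$ and $|\varsigma|\leqslant1/4p$, then
\[
\Big|\sum_{j=0}^p(-1)^j\binom pjF(j\varsigma)\Big|\leqslant C_p\big(|\varsigma|^p\sup|F|+\sup|\db F|\big).
\]
\end{lemma}

\begin{proof}
Let $F_0$ be the iterated Cauchy integral of $F$, and apply the Cauchy--Pompeiu formula to one variable at a time.
The last claim follows from the Cauchy estimate for $F_0^{(p)}$.
\end{proof}

\section{Asymptotically locally complex hyperbolic manifolds}\label{sec:ALCH}

\subsection{Local models}
We first compare small balls with balls of the model, using distance functions as coordinates.

\begin{lemma}\label{lem:chart}
There exist $\sigma_0,\eps_0,C>0$, depending only on $n$, with the following property.
Assume that on $B(x,3)$ the injectivity radius is at least $3$ and $|R-R^0|+|\nabla J|\leqslant\eps\leqslant\eps_0$.
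Then there is a smooth embedding $u\colon B(x,\sigma_0)\to\mathcal U$, sending $x$ to $o=(0,i)$, such that
\[
|u^*g_0-g|+|u^*J_0-J|+|\nabla du|\leqslant C\eps.
\]
\end{lemma}

\begin{proof}
Identify $T_xM$ unitarily with $T_o\mathcal U$, and fix an orthonormal basis $(e_k)$.
Let $D_k=\dist(\exp_xe_k,\cdot)$, and let $D^0_k$ be the corresponding function on $\mathcal U$.
In a parallel frame along a geodesic, $J$ is constant up to $O(\eps)$.
The Jacobi equation therefore gives
\[
\nabla^2D_k=\mathcal H(D_k,\nabla D_k,J)+O(\eps)\quad\text{on }B(x,\tfrac12),
\]
where $\mathcal H(d,\nu,J)$ is $0$ on $\nu$, $\coth d$ on $J\nu$, and $\frac12\coth\frac d2$ on $\{\nu,J\nu\}^\perp$.
Along a geodesic issued from $x$, and in a parallel frame, this is a differential equation for $(D_k,\nabla D_k)$.
It agrees with the model equation up to $O(\eps)$ and has the same initial data.
Hence the $2$-jet of $D=(D_k)$ at $\exp_xv$ agrees up to $O(\eps)$ with that of $D^0=(D_k^0)$ at $\exp_ov$.
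Since $D^0$ is a chart near $o$, the map $u=(D^0)^{-1}\circ D$ has the required properties, by the chain rule.
\end{proof}

Such a map sends geodesics to curves of acceleration $O(\eps)$.
Consequently, two such maps differ on a common ball by a holomorphic isometry of $\mathcal U$, up to an error $O(\eps)$ in $\mathcal C^2$ norm.
Indeed, it suffices to match their $1$-jets at one point up to $O(\eps)$.

\subsection{Smoothing}
From now on, and until the end of section \ref{sec:contact}, we work under the assumptions of Theorem \ref{thm:A}.
We extend $\eps$ by a constant to $\R_-$, and we allow ourselves to replace it finitely many times by $\eps(\cdot-C)$.
This affects neither its integrability nor an exponential rate.
We write $T=\Oi(f)$ if $|\nabla^kT|=O(f)$ for every $k\geqslant0$.

\begin{proposition}\label{prop:smooth}
On a neighbourhood of infinity, there exist an almost Hermitian structure $(\tilde g,\tilde J)$ and a smooth function $t$ such that $|\tilde g-g|+|\tilde J-J|=O(\eps)$, $t-r$ is bounded, and $|dt|_{\tilde g}=1$.
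The level sets of $t$ are diffeomorphic to $\partial K$.
With respect to $(\tilde g,\tilde J)$ and $t$, it holds that
\[
R-R^0=\Oi(\eps),\quad\nabla\tilde J=\Oi(\eps),\quad S=\Oi(1),\quad S\geqslant\tfrac14\text{ on }X^\perp.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an atlas.}
Let $\sigma=\sigma_0/100$, and let $(x_i)$ be a maximal $\sigma$-separated set in a small neighbourhood of infinity.
Let $u_i$ be the charts of Lemma \ref{lem:chart}, seen as maps into the ball model.
When $\dist(x_i,x_j)<6\sigma$, choose a holomorphic isometry $\gamma_{ji}$ with $u_j=\gamma_{ji}u_i+O(\eps)$ in $\mathcal C^2$.
Then $\gamma_{jl}\gamma_{li}=\gamma_{ji}+O(\eps)$ in the isometry group.
Colour the points with finitely many colours $1,\dots,c_0$, so that points of the same colour are more than $20\sigma$ apart.
Fix radii $3\sigma>\sigma_1>\dots>\sigma_{c_0}>2\sigma$.

We construct, by induction on $c$, charts $v_i$ on $B(x_i,3\sigma)$ for the points of colour at most $c$, such that $v_i=u_i+O(\eps)$ in $\mathcal C^2$ and
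\begin{equation}\label{eq:compat}
v_j\circ v_i^{-1}=\gamma_{ji}+O(\eps)\text{ in every }\mathcal C^k,\text{ over }B(x_i,\sigma_c)\cap B(x_j,\sigma_c).
\end{equation}
For $c=1$, take $v_i=u_i$.
Assume that the colours up to $c$ are done.
For these points, let $\chi_i$ be a fixed cut-off function composed with $v_i$, equal to $1$ on $B(x_i,\sigma_{c+1})$ and supported in $B(x_i,\sigma_c)$.
Let $\hat\chi_i=\chi_i\prod_{l<i}(1-\chi_l)$.
For $x_j$ of colour $c+1$, set
\[
v_j=u_j+\sum_i\hat\chi_i\,(\gamma_{ji}v_i-u_j).
\]
Then $v_j=u_j+O(\eps)$ in $\mathcal C^2$.
On $B(x_i,\sigma_{c+1})$ we have $\sum_l\hat\chi_l=1$, so that $v_j=\sum_l\hat\chi_l\gamma_{jl}v_l$.
By the induction hypothesis, in the chart $v_i$, each $\hat\chi_l$ is bounded in every $\mathcal C^k$, and $\gamma_{jl}v_l=\gamma_{ji}v_i+O(\eps)$ in every $\mathcal C^k$.
This proves \eqref{eq:compat} for $c+1$.

\emph{Step 2: the structure.}
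Let $(\hat\chi_i)$ now be a partition of unity built in the same way from all the charts, subordinate to the balls $B(x_i,2\sigma)$.
Set $\tilde g=\sum\hat\chi_iv_i^*g_0$.
Define $I$ by $\tilde g(I\cdot,\cdot)=\sum\hat\chi_iv_i^*\omega_0$, and set $\tilde J=I(-I^2)^{-1/2}$.
By \eqref{eq:compat}, in each chart, $(\tilde g,\tilde J)=(g_0,J_0)+O(\eps)$ in every $\mathcal C^k$.
This gives the estimates on $R-R^0$ and $\nabla\tilde J$.
Moreover, $\tilde g-g$ and $\tilde J-J$ are $O(\eps)$ in $\mathcal C^1$.

\emph{Step 3: the function $t$.}
For $r_0$ large, $\tilde g$ has curvature at most $-\frac15$ on $\{r\geqslant r_0\}$, and the level sets of $r$ have principal curvatures at least $\frac14$ for $\tilde g$.
The outward normal $\tilde g$-geodesics from $\Sigma=\{r=r_0\}$ thus stay in $\{r>r_0\}$ and have no focal points.
The normal exponential map $\R_+\times\Sigma\to\{r\geqslant r_0\}$ is then a local isometry for a complete metric, hence a covering.
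It is one-to-one over $\Sigma$, hence a diffeomorphism.
Let $t=r_0+\dist_{\tilde g}(\cdot,\Sigma)$.
Since $|\tilde g-g|=O(\eps)$ and $\eps$ is integrable, $t-r$ is bounded.
By Riccati comparison, $S$ is bounded and $S\geqslant\frac14$ on $X^\perp$.

It remains to bound $T_k=\nabla^kt$ for $k\geqslant3$.
Differentiating the Riccati equation and commuting derivatives gives
\begin{equation}\label{eq:damp}
\nabla_XT_k=-\sum_{i=1}^kT_k(\dots,S\,\cdot\,,\dots)+Q_k,
\end{equation}
where $S$ acts on the $i$-th argument, and $Q_k$ is polynomial in the $T_j$, $j<k$, and in the derivatives of $R$.
The integral curves of $X$ are geodesics along which $t$ is affine, so $T_k(X,\dots,X)=0$.
Every other component is damped in \eqref{eq:damp}.
By induction, $\frac12X|T_k|^2\leqslant-\frac14|T_k|^2+C|T_k|$, and $T_k$ is bounded.
\end{proof}

\section{The contact structure}\label{sec:contact}

The conclusions of Theorems \ref{thm:A} and \ref{thm:B} are insensitive to a perturbation of $(g,J)$ of size $O(\eps)$.
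In this section, we therefore work with the structure of Proposition \ref{prop:smooth}, and we drop the tildes.

\subsection{The contact form}
On $X^\perp$, set
\[
A=S+S_0,\qquad\lambda=\tfrac12\,\alpha\circ A,\qquad\Theta=\pi\circ A.
\]
Since $A\geqslant\frac12$, both $A$ and $A^{-1}$ are $\Oi(1)$.
The role of $A$ is to select the growing part of a Jacobi field.
Indeed, if $Y\perp X$ commutes with $X$, then $\nabla_XY=SY$, and \eqref{eq:riccati} gives
\begin{equation}\label{eq:AY}
\nabla_X(AY)=S_0AY+BY,\qquad B=\Oi(\eps).
\end{equation}
It follows that $\mathcal L_X\lambda=\lambda+\Oi(\eps)$ on the level sets of $t$.
By Lemma \ref{lem:app}, on these level sets,
\begin{equation}\label{eq:dlambda}
d\lambda=\omega(\Theta\cdot,\Theta\cdot)+\Oi(\eps).
\end{equation}
The map $\Theta$ is an isomorphism from $\ker\lambda$ onto $\{X,JX\}^\perp$, with bounded inverse.
Hence, for $t\geqslant t_0$ large, $d\lambda$ is uniformly non-degenerate on $\ker\lambda$, and $\lambda$ is a contact form on each level set.

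Following Gray's argument, let $U\in\ker\lambda\subset X^\perp$ be defined by
\[
d\lambda(U,\cdot)=-(\mathcal L_X\lambda-\lambda)\quad\text{on }\ker\lambda,
\]
and let $\hat X=X+U$.
Then $U=\Oi(\eps)$ and $\hat Xt=1$.
On the level sets, $\mathcal L_{\hat X}\lambda=(1+\mu)\lambda$ with $\mu=\Oi(\eps)$.
We use the flow of $\hat X$ to identify $\{t\geqslant t_0\}$ with $[t_0,+\infty)\times N$, so that $\hat X=\partial_t$.
On the level sets, we then have
\begin{equation}\label{eq:lambda}
\lambda=e^{t+\varphi}\theta,\qquad\partial_t\varphi=\mu,
\end{equation}
where $\theta=e^{-t_0}\lambda|_{t=t_0}$ is a smooth contact form on $N$.
In particular, $\ker\lambda=H$ does not depend on $t$.
Since $U=\Oi(\eps)$, equation \eqref{eq:AY} still holds, with another $B$, if $X$ is replaced by $\hat X$ and $Y$ is a vector field on $N$.

\subsection{Higher order estimates}

\begin{lemma}\label{lem:V}
Let $V$ be a smooth horizontal field on $N$, and let $v=e^{-t/2}\Theta V$.
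Then $\nabla_{\hat X}v=B'v$, with $B'=\Oi(\eps)$ independent of $V$.
Moreover, $v$ and $e^{-t/2}V$ are $\Oi(1)$.
\end{lemma}

\begin{proof}
Since $\lambda(V)=0$, we have $AV=\Theta V$ and $S_0AV=\frac12AV$.
The equation thus follows from \eqref{eq:AY}, with $B'=BA^{-1}$.
As $\eps$ is integrable, $v$ is bounded.

Let $T_k=\nabla^kv$, and assume that $T_0,\dots,T_{k-1}$ and their $\hat X$-derivatives are bounded.
Since $\nabla\hat X=S+\Oi(\eps)$, commuting derivatives gives
\[
\nabla_{\hat X}T_k=-\sum_{i=1}^kT_k(\dots,S\,\cdot\,,\dots)+O(\eps|T_k|)+O(1).
\]
The only undamped component is
\[
T_k(X,\dots,X)=(\nabla_{\hat X}T_{k-1})(X,\dots,X)-T_k(U,X,\dots,X)=O(1+\eps|T_k|).
\]
Hence $\hat X|T_k|^2\leqslant-\frac14|T_k|^2+C$ for $t$ large.
It follows that $T_k$ is bounded, and so is $\nabla_{\hat X}T_k$.
Finally, $e^{-t/2}V=A^{-1}v$.
\end{proof}

For horizontal fields $V,V'$, set $\gamma_t(V,V')=g(v,v')$ and $\omega_t(V,V')=\omega(v,v')$.
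Let $J_t=\Theta^{-1}J\Theta$ on $H$, so that $\omega_t=\gamma_t(J_t\cdot,\cdot)$.
By Lemma \ref{lem:V}, the $t$-derivatives of $\gamma_t(V,V')$, $\omega_t(V,V')$ and $\varphi$ are $\Oi(\eps)$.
By the same lemma, each horizontal derivative of an $\Oi$ quantity costs a factor $e^{t/2}$.
Hence, if $F$ is one of these three functions,
\begin{equation}\label{eq:LP}
V_1\cdots V_k\partial_tF=O(e^{kt/2}\eps).
\end{equation}
We can now construct the boundary.

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:V}, $\partial_t\gamma_t=O(\eps)\gamma_t$.
Thus $\gamma_t$ converges uniformly to a positive definite form $\gamma_\infty$.
Likewise, $\omega_t$, $J_t$ and $\varphi$ converge to limits $\omega_\infty$, $J_H$ and $\varphi_\infty$.
All the errors are $O(\int_t^\infty\eps)$.
By \eqref{eq:dlambda} and \eqref{eq:lambda}, $\omega_\infty=e^{\varphi_\infty}d\theta$ on $H$.
Therefore $d\theta(\cdot,J_H\cdot)=e^{-\varphi_\infty}\gamma_\infty$ is symmetric and positive definite.
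In the exponential case, the regularity of $J_H$ follows from \eqref{eq:LP} and Lemma \ref{lem:LP}.

It remains to compare $(g,J)$ with \eqref{eq:model}.
Set
\[
\eps_*(t)=\int_t^\infty\eps+e^{-t/2}\Big(1+\int_0^te^{s/2}\eps(s)\,ds\Big).
\]
Then $\eps=O(\eps_*)$ and $\eps_*\to0$.
In the exponential case, $\eps_*=O(e^{-\min\{a,1/2\}t})$.
By \eqref{eq:SS0}, $A=2S_0+O(\eps_*)$.
Let $\xi$ be the Reeb field of $\theta$.
We have $A\xi=2e^{t+\varphi}JX+\Theta\xi$, and \eqref{eq:AY} gives
\[
\nabla_{\hat X}\Theta\xi=\tfrac12\Theta\xi+O\big(\eps(e^t+|\Theta\xi|)\big).
\]
By Gr\"onwall's inequality,
\begin{equation}\label{eq:xi}
|\Theta\xi|\leqslant Ce^{t/2}\Big(1+\int_0^te^{s/2}\eps(s)\,ds\Big)\leqslant Ce^t\eps_*.
\end{equation}
Consequently, the fields $\partial_t$, $e^{-t-\varphi}\xi$ and $e^{-t/2}V$ are equal to $X$, $JX$ and $v$, up to $O(\eps_*)$.
In particular,
\[
g=dt^2+e^{2(t+\varphi)}\theta\otimes\theta+e^{t+\varphi}d\theta(\cdot,J_H\cdot)+O(\eps_*).
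\]
Up to the same error, $J$ sends $\partial_t$ to $e^{-t-\varphi}\xi$ and acts as $J_H$ on $H$.

Finally, $\partial_t\varphi=O(\eps)$.
Integrating \eqref{eq:LP} with $k=1,2$ gives $V\varphi=O(e^{t/2}\eps_*)$ and $\xi\varphi=O(e^t\eps_*)$.
Thus $|d\varphi|=O(\eps_*)$, and we conclude by taking $t+\varphi$ as the new variable $t$.
\end{proof}

\subsection{Integrability}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $V,V'$ be smooth horizontal fields.
On a level set, consider $Y=V+iJ_tV$ and $Y'=V'+iJ_tV'$.
They have norm $O(e^{t/2})$, and $J+i$ annihilates $\Theta Y$ and $\Theta Y'$.
We have
\[
\Theta[Y,Y']=\pi\nabla_Y(\Theta Y')-\pi\nabla_{Y'}(\Theta Y)-\pi(d^\nabla\Theta)(Y,Y').
\]
Apply $J+i$.
Since $\nabla J=O(\eps)$, the first two terms contribute $O(e^t\eps)$.
So does the third one, by Lemma \ref{lem:app}.

Write $[Y,Y']=c\,\xi+Y''$ with $Y''$ horizontal.
Since $\omega(\Theta Y,\Theta Y')=0$, equations \eqref{eq:dlambda} and \eqref{eq:lambda} give $c=-d\theta(Y,Y')=O(\eps)$.
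By \eqref{eq:xi}, it follows that $(J+i)\Theta Y''=O(e^t\eps)$, that is,
\[
|(J_t+i)Y''|_{\gamma_t}=O(e^{(1/2-a)t}).
\]
As $a>\frac12$, Lemma \ref{lem:LP} shows that $J_t\to J_H$ together with its first horizontal derivatives.
These are the only derivatives occurring in $[Y,Y']$.
In the limit, $[V+iJ_HV,V'+iJ_HV']$ is a section of $H^{0,1}$.
\end{proof}

\section{Bounded holomorphic functions}\label{sec:bounded}

In this section, $(M,g,J)$ is a K\"ahler manifold satisfying one of the assumptions of Theorem \ref{thm:C}, and $\Hol(M)$ is its space of holomorphic functions.
In case (1), we take for $K$ a closed unit ball.
The conclusions of Lemma \ref{lem:inj} then hold by comparison, and the constants of the main estimates depend only on $n$.

\subsection{Weighted estimates}
By Lemma \ref{lem:inj}, $i\partial\db r\geqslant c\,\omega$ outside a compact set.
We claim that there is a function $\phi\colon M\to[-\infty,+\infty)$, equal to $r$ outside a compact set, with $i\partial\db\phi\geqslant c\,\omega$ on $M$ for some $c>0$.
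In case (1), take a suitable convex function of the distance to the centre of $K$.
In case (2), take a convex function of $r$ which is constant on a large compact set, and add a small multiple of a cut-off of the Col\c{t}oiu--Mihalache function.

Let $\rho$ be a continuous function with $C^{-1}e^{-r}\leqslant\rho\leqslant Ce^{-r}$.
For $s$ large, let $G\beta$ be the solution of $\db u=\beta$ of minimal norm in $L^2(e^{-2s\phi})$.
The operator $G$ is linear.
We say that a function $\Omega>0$ is \emph{tempered}, with constant $A_0$, if $\Omega(y')\leqslant A_0e^{A_0\dist(y,y')}\Omega(y)$ for all $y,y'$.

\begin{lemma}\label{lem:G}
Given $A_0$, and for every $s$ large enough, there exists $C$ with the following property.
Let $\beta$ be a smooth, bounded, $\db$-closed $(0,1)$-form supported in $\{\phi=r\}$, and let $\Omega$ be tempered with constant $A_0$.
If $|\beta|\leqslant\rho^{-s}\Omega$, then $|G\beta|\leqslant C\rho^{-s}\Omega$.
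\end{lemma}

\begin{proof}
We use the argument of \textsc{Berndtsson} and \textsc{Charpentier} \cite{BC}.
Volumes of balls grow at most exponentially.
We can thus fix $A_1$ such that $\int_Me^{(2A_0-A_1)\dist(y,\cdot)}\leqslant C$ for all $y$.
Given $y$, a partition of unity provides a smooth function $\psi$ such that $\psi+A_1\dist(y,\cdot)$, $\nabla\psi$ and $\nabla^2\psi$ are bounded, independently of $y$.

Let $u=G\beta$.
Since $\psi$ is bounded above, $ue^\psi$ belongs to $L^2(e^{-2s\phi-\psi})$ and is orthogonal to the holomorphic functions of this space.
It is therefore the minimal solution of its own $\db$-equation, and for $s$ large,
\[
\int|u|^2e^{\psi-2s\phi}\leqslant\frac Cs\int|\beta+u\,\db\psi|^2e^{\psi-2s\phi},
\]
with $C$ independent of $s$.
For $s$ large, the term in $u$ is absorbed.
Since $\phi\leqslant r+C$, we get, with constants now depending on $s$,
\[
\rho(y)^{2s}\int_{B(y,1)}|u|^2\leqslant C\int_M\Omega^2e^\psi\leqslant C\,\Omega(y)^2.
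\]
We conclude by \eqref{eq:local}.
\end{proof}

\begin{lemma}\label{lem:runge}
There exists $s_0$ such that the holomorphic functions which are $O(\rho^{-s_0})$ are dense in $\Hol(M)$.
\end{lemma}

\begin{proof}
Choose $s_0$ with $2s_0\,i\partial\db\phi+\mathrm{Ric}\geqslant\omega$.
For $\kappa>0$ small and $T$ large, $\psi=\max\{e^{-\kappa T}-e^{-\kappa r},0\}$ is bounded and plurisubharmonic.
Let $\chi$ have compact support and equal $1$ on $\{r\leqslant T+1\}$.
Given $f\in\Hol(M)$, let $u_k$ be the minimal solution of $\db u_k=f\,\db\chi$ for the weight $2s_0\phi+k\psi$.
As $\psi>0$ on the support of $\db\chi$, and $\psi=0$ on $\{r\leqslant T\}$, we have $u_k\to0$ locally uniformly on $\{r<T\}$.
The functions $\chi f-u_k$ are holomorphic, and they are $O(\rho^{-s_0})$ by \eqref{eq:local}.
\end{proof}

We fix an integer $s\geqslant s_0+2$ for which Lemma \ref{lem:G} applies, and we set $p=s+2$.

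\subsection{The extrapolation operator}
Assume that a neighbourhood of infinity is identified with a collar $(0,\rho_0]\times N$, with $\rho$ as first coordinate.
Let $L$ be a large constant, and let $h>0$ be such that $Lh$ is small.
Set $\tau(\rho,q)=(\rho+2h,q)$.
For $f\in\Hol(M)$, define near infinity
\[
\cE f=\sum_{j=1}^p(-1)^{j+1}\binom pjf\circ\tau^j.
\]
This function only involves the values of $f$ on $\{\rho\geqslant2h\}$, and $f-\cE f$ is a finite difference of order $p$.
Let $\chi_h$ be a fixed cut-off function of $\rho/Lh$, equal to $1$ for $\rho\leqslant Lh$ and to $0$ for $\rho\geqslant2Lh$.
We define
\begin{equation}\label{eq:T}
\tilde f=f+\chi_h(\cE f-f),\qquad\cT_hf=\tilde f-G\db\tilde f.
\end{equation}
Note that
\begin{equation}\label{eq:dbar}
\db\tilde f=\chi_h\,\db\cE f+(\cE f-f)\,\db\chi_h.
\end{equation}
This form will be shown to be bounded.
Then $\cT_h$ is a linear map from $\Hol(M)$ to itself, and $\cT_h1=1$.

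\begin{proof}[Proof of Theorem \ref{thm:C}]
We use the collar given by the normal exponential map, with $\rho=e^{-r}$, and Lemma \ref{lem:G} with $\Omega=1$.
Let $\eps=\eps_n$ in case (1), and let $\eps>0$ be arbitrarily small in case (2).
By \eqref{eq:SS0}, for $\rho$ small, $|S-S_0|\leqslant C\eps$ and $S\geqslant\frac13$ on $X^\perp$.

The map $\tau^j$ moves a point inwards along its radial geodesic, by a distance $T=\log(1+2jh/\rho)$.
In a parallel frame, $S_0$ is constant.
The differential $d\tau^j$ multiplies $X$ by $e^{-T}$, and on $X^\perp$ it is the backward resolvent of $Y'=SY$.
This resolvent has norm at most $e^{-T/3}$, and differs from $e^{-TS_0}$ by at most $C\eps Te^{-T/3}$.
The map which is $e^{-T}$ on $X$ and $e^{-TS_0}$ on $X^\perp$ is complex linear.
Hence
\[
|d\tau^j|\leqslant\Big(\frac{\rho}{\rho+2jh}\Big)^{1/3},\qquad|J\circ d\tau^j-d\tau^j\circ J|\leqslant C\eps.
\]
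For $f\in\Hol(M)$, set $D_h(f)=\sup_{\rho\geqslant h}(h/\rho)^{1/3}|df|$, and write $D=D_h(f)$.
On the support of $\chi_h$, we obtain
\[
|d\cE f|\leqslant CD(\rho/h)^{1/3},\qquad|\db\cE f|\leqslant C\eps DL^{1/3}.
\]

Let $y$ be a point with $Lh\leqslant\rho(y)\leqslant2Lh$, and let $u$ be the chart of Lemma \ref{lem:chart} at $y$.
After a rotation, $u(\tau^jy)=(0,\,i+2ijh/\rho(y))+O(\eps)$ for $0\leqslant j\leqslant p$.
On a fixed small disc of the line $\{z=0\}$ centred at $o$, the function $f\circ u^{-1}-f(y)$ and its differential are bounded by $CDL^{1/3}$, and its $\db$ is bounded by $C\eps DL^{1/3}$.
Lemma \ref{lem:cauchy} gives
\[
|\cE f-f|(y)\leqslant CDL^{1/3}(L^{-p}+\eps).
\]
By \eqref{eq:dbar} and Lemma \ref{lem:G}, we deduce that on $M$,
\[
|d\tilde f|\leqslant CD(\rho/h)^{1/3},\qquad|G\db\tilde f|\leqslant CD(L^{-1}+\eps L^{s+1})(h/\rho)^s.
\]
Here $C$ does not depend on $L$, $\eps$ or $h$.
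These bounds control the oscillation of $\cT_hf$ on unit balls.
By \eqref{eq:local}, for $\ell\in(0,1)$,
\[
D_{\ell h}(\cT_hf)\leqslant C\big(\ell^{1/3}+\ell^{-s}(L^{-1}+\eps L^{s+1})\big)D_h(f).
\]
We choose $\ell$, then $L$, then $\eps$, so that the factor is at most $\frac12$.
In case (1), this defines $\eps_n$.
With these choices, we also have
\begin{equation}\label{eq:incr}
|\cT_hf-f|\leqslant CD_h(f)(h/\rho)^s\quad\text{on }\{\rho\geqslant h\}.
\end{equation}

Let $f_0\in\Hol(M)$ be $O(\rho^{-s_0})$, and let $h_0$ be small.
Set $h_j=\ell^jh_0$, $f_{j+1}=\cT_{h_j}f_j$ and $D_j=D_{h_j}(f_j)\leqslant2^{-j}D_0$.
By \eqref{eq:incr}, $(f_j)$ converges locally uniformly to some $f\in\Hol(M)$.
Using \eqref{eq:incr}, and integrating $df_{j+1}$ along radial geodesics, we get
\[
\sup_{\rho\geqslant h_{j+1}}|f_{j+1}|\leqslant\sup_{\rho\geqslant h_j}|f_j|+CD_j.
\]
Hence $f$ is bounded.
Moreover, $D_0=O(h_0^{-s_0})$ by \eqref{eq:local}, so that $f-f_0=O(h_0^{s-s_0})$ on each compact set.
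Letting $h_0\to0$ and using Lemma \ref{lem:runge} proves the density.
In case (1), $\phi$ is a smooth strictly plurisubharmonic exhaustion, so $M$ is Stein, and the last claim follows.
\end{proof}

\section{The complex structure up to the boundary}\label{sec:embedding}

\subsection{Notations}
We now work under the assumptions of Theorem \ref{thm:D}.
We use the collar of Theorem \ref{thm:A}, with $\rho=e^{-t}$, and we extend $\rho$ to a function larger than $\rho_0$ on the rest of $M$.
Then $g-g_\infty$ and $J-J_\infty$ are $O(\rho^a)$.
The map $\tau$ preserves $J_\infty$ and contracts $g_\infty$.
Hence, for $f\in\Hol(M)$ and $1\leqslant j\leqslant p$,
\begin{equation}\label{eq:tau}
|\db(f\circ\tau^j)|\leqslant C(\rho+h)^a\,|df|\circ\tau^j.
\end{equation}

For $q\in N$, choose a Darboux chart $\psi_q(z,u)$ centred at $q$, with $\psi_q^*\theta=\theta_0$, in which $J_H(q)$ is the standard structure.
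We take these charts of uniform size, and uniformly bounded in $\mathcal C^\infty$ together with their inverses.
Near any given point, they can be chosen continuous in $q$.
The map $(z,w)\mapsto(\varrho,\psi_q(z,\re w))$ defines coordinates $\zeta=(z,w)\in\overline{\mathcal U}$ near $q$ in $\overline M$, with $\varrho=\rho$.
We call them \emph{the coordinates at $q$}.
Since $J_H\in\Gamma^{2a}$, in these coordinates,
\begin{equation}\label{eq:coord}
|g-g_0|+|J-J_0|\leqslant C\|\zeta\|^{2a}.
\end{equation}
Set $d_q(\rho,q')=\rho^{1/2}+d_N(q,q')$ on the collar, and $d_q=1$ elsewhere.
Near $q$, $d_q$ is comparable to $\|\zeta\|$.
For $\delta>0$, set
\[
\Omega_{q,\delta}=(1+d_q/\delta)^3,\qquad\|f\|_{q,\delta}=\sup_{\rho\geqslant\delta^2}|f|/\Omega_{q,\delta}.
\]
A path of length $1$ at level $\rho$ changes $\rho$ by a bounded factor, and its projection to $N$ has $d_N$-diameter $O(\rho^{1/2})$.
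The weights $\Omega_{q,\delta}$ are therefore tempered, with a uniform constant $A_0$.
We choose $s$ accordingly.

Let $\cP$ be the space spanned by $1$, $z_j$, $z_jz_k$ and $w$.
We write $P=P^0+P^1+P^2$ for the homogeneous parts of $P\in\cP$, and $|P|_\delta=\sum_k\delta^k|P^k|$.
Given $q$, we view $P$ as a function on $M$ through the coordinates at $q$, extended by zero outside the chart.
Then $\|P\|_{q,\delta}\leqslant C|P|_\delta$.

\subsection{The iteration}

\begin{lemma}\label{lem:step}
There exist $\ell\in(0,1)$, $L$, $\delta_0$ and $C$ with the following property.
Let $\delta\leqslant\delta_0$, $h=\delta^2$, $q\in N$, $f\in\Hol(M)$ and $P\in\cP$.
Set $e=\|f-P\|_{q,\delta}$ and $m=|P|_\delta$.
Then there exists $P'\in\cP$ such that
\begin{gather}
|P'-P|_\delta\leqslant Ce,\qquad\|\cT_hf-P'\|_{q,\ell\delta}\leqslant\tfrac12\ell^{2+2a}e+C\delta^{2a}m,\label{eq:step}\\
|\cT_hf-f|\leqslant C(e+\delta^{2a}m)(h/\rho)^s\,\Omega_{q,\delta}\quad\text{on }\{\rho\geqslant h\}.\label{eq:step2}
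\end{gather}
\end{lemma}

\begin{proof}
Write $\Omega=\Omega_{q,\delta}$ and $\eta=\delta^{2a}(e+m)$.
In this proof, $C$ does not depend on $L$ or $\ell$.
By \eqref{eq:local}, $|f|+|df|\leqslant C(e+m)\Omega$ on $\{\rho\geqslant\frac32h\}$.

In the coordinates at $q$, $\tau$ is the translation $w\mapsto w+2ih$.
Thus $\cE P=P$, except near the edge of the chart.
There, and outside the chart, $d_q$ is bounded below, so that $|P|\leqslant C\delta^{-2}m\leqslant C\eta\,\Omega$, and $P$ can be replaced by $0$ at the cost of an error $C\eta\,\Omega$.
It follows that
\begin{equation}\label{eq:a}
|\tilde f-P|\leqslant C(e+\eta)\Omega\quad\text{on }M.
\end{equation}

\emph{The correction.}
By \eqref{eq:tau}, the first term of \eqref{eq:dbar} is at most $C_L\eta\,\Omega$.
For the second, let $y$ satisfy $Lh\leqslant\rho(y)\leqslant2Lh$, and consider the disc
\[
\{z=z(y),\ |w-w(y)|\leqslant Lh/2\}.
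\]
It has bounded diameter.
It is tangent to $\xi$ and $\partial_\rho$, hence $J_\infty$-holomorphic.
After rescaling it to the unit disc, $f-P$ is bounded by $Ce\,\Omega(y)$, and its $\db$ is bounded by $C_L\eta\,\Omega(y)$.
Lemma \ref{lem:cauchy} gives
\[
|\cE f-f|(y)\leqslant(CL^{-p}e+C_L\eta)\,\Omega(y).
\]
If $y$ is near the edge of the chart or outside it, the same bound is obtained by applying this argument to $f$, in the coordinates at the projection of $y$ to $N$.
Since $\db\tilde f$ is supported in $\{\rho\leqslant2Lh\}$, Lemma \ref{lem:G} yields
\begin{equation}\label{eq:b}
|G\db\tilde f|\leqslant(CL^{-1}e+C_L\eta)(h/\rho)^s\,\Omega.
\end{equation}

\emph{The new polynomial.}
Consider the polydisc $\{|z_j|\leqslant c\delta,\ |w|\leqslant c\delta^2\}$, with $c$ small and fixed.
Its translates by $\tau^j$, $j\geqslant1$, lie in $\{\varrho\geqslant\frac32h\}$.
Hence $\cE f-P=\cE(f-P)$ is defined on the whole polydisc.
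It is bounded by $Ce$, and by \eqref{eq:coord}, its standard $\db$ is bounded by $C\eta$ after rescaling.
By Lemma \ref{lem:cauchy}, on the polydisc of half the size, it differs by at most $C\eta$ from a holomorphic function bounded by $Ce$.
Let $P'-P$ be the Taylor polynomial of weighted degree $2$ of this function at the origin.
Then $|P'-P|_\delta\leqslant Ce$, and
\[
|\tilde f-P'|\leqslant Ce\,(d_q/\delta)^3+C\eta\,\Omega\quad\text{on }M.
\]
Indeed, this is Taylor's formula where $d_q/\delta$ is small, and it follows from \eqref{eq:a} elsewhere.

We have $(d_q/\delta)^3\leqslant\ell^3\Omega_{q,\ell\delta}$ and $\Omega\leqslant\Omega_{q,\ell\delta}$.
With \eqref{eq:b}, this gives
\[
\|\cT_hf-P'\|_{q,\ell\delta}\leqslant C(\ell^3+\ell^{-2s}L^{-1})e+C_L\ell^{-2s}\delta^{2a}(e+m).
\]
Since $2+2a<3$, we obtain \eqref{eq:step} by choosing $\ell$, then $L$, then $\delta_0$.
Finally, $\tilde f=f$ for $\rho\geqslant2Lh$, so \eqref{eq:step2} follows from \eqref{eq:a} and \eqref{eq:b}.
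\end{proof}

Set $\delta_j=\ell^j\delta_0$, and let $\mathcal C_q=\{d_q^2\leqslant16\rho\}$ be an approach region to $q$.

\begin{proposition}\label{prop:iter}
Let $i\geqslant0$ and $f_i\in\Hol(M)$, and set $f_{j+1}=\cT_{\delta_j^2}f_j$ for $j\geqslant i$.
Let $q\in N$, $P\in\cP$, $e=\|f_i-P\|_{q,\delta_i}$ and $m=|P|_{\delta_i}$.
Then $(f_j)$ converges locally uniformly to some $f\in\Hol(M)$, and
\begin{equation}\label{eq:inside}
|f-f_i|\leqslant C(e+m)\,\delta_i^{2s-3}\rho^{-s}\quad\text{on }\{\rho\geqslant\delta_i^2\}.
\end{equation}
Moreover, there are homogeneous polynomials $\Pi_q^kf\in\cP$ of degree $k\in\{0,1,2\}$, each being defined provided that the previous ones vanish, such that
\begin{gather}
|f-\Pi^k_qf|\leqslant C(e+m)(d_q/\delta_i)^{k+2a}\quad\text{on }\mathcal C_q\cap\{\rho\leqslant\delta_i^2\},\label{eq:cone}\\
|\Pi^k_qf-P^k|_{\delta_i}\leqslant C(e+\delta_i^{2a}m).\label{eq:jet}
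\end{gather}
The constant $C$ does not depend on $i$, $q$, $f_i$ or $P$.
\end{proposition}

\begin{proof}
Starting from $P_i=P$, Lemma \ref{lem:step} gives polynomials $P_j$.
Set $e_j=\|f_j-P_j\|_{q,\delta_j}$, $m_j=|P_j|_{\delta_j}$ and $\sigma_j=\delta_j/\delta_i$.
By \eqref{eq:step},
\[
e_j\leqslant C\sigma_j^{2a}\big(e+\max_{l\leqslant j}m_l\big),\qquad m_{j+1}\leqslant m_j+Ce_j.
\]
Since $\prod(1+C\sigma_j^{2a})$ converges, the following property holds for $\mu=0$:
\begin{equation}\tag{$H_\mu$}
m_j\leqslant C(e+m)\sigma_j^\mu\quad\text{for all }j\geqslant i.
\end{equation}
The convergence of $(f_j)$ and \eqref{eq:inside} now follow from \eqref{eq:step2}, because $\Omega_{q,\delta_j}\leqslant C\delta_j^{-3}$.

Assume that $(H_\mu)$ holds for some $\mu\in[0,2]$.
Then \eqref{eq:step} gives
\[
e_j+|P_{j+1}-P_j|_{\delta_j}\leqslant C(e+\delta_i^{2a}m)\sigma_j^{\mu+2a}.
\]
We sum these increments degree by degree.
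If $k<\mu+2a$, then $P_j^k$ has a limit $\Pi^k$, and
\begin{equation}\label{eq:low}
|P_j^k-\Pi^k|_{\delta_j}\leqslant C(e+\delta_i^{2a}m)\sigma_j^{\mu+2a}.
\end{equation}
If $k>\mu+2a$, then $|P_j^k|_{\delta_j}\leqslant C(e+m)\sigma_j^{\mu+2a}$.

Now let $k\in\{1,2\}$, and suppose that $(H_{k-1})$ holds and that $\Pi^0,\dots,\Pi^{k-1}$ vanish.
These estimates show that $(H_\mu)$ implies $(H_{\min\{\mu+2a,k\}})$, whenever $k-1\leqslant\mu<k$ and $\mu+2a\neq k$.
The case of equality is avoided by slightly decreasing $\mu$.
Hence $(H_k)$ holds after finitely many steps.

For $k\in\{0,1,2\}$, we apply the above with $\mu=k$, and we set $\Pi^k_qf=\Pi^k$.
Then \eqref{eq:jet} is \eqref{eq:low} for $j=i$, and
\[
\|f_j-\Pi^k\|_{q,\delta_j}\leqslant C(e+m)\sigma_j^{k+2a}.
\]
Let $y\in\mathcal C_q$ with $\delta_j^2<\rho(y)\leqslant\delta_{j-1}^2$ and $j>i$.
For $l\geqslant j$, we have $\Omega_{q,\delta_l}(y)\leqslant C(\delta_j/\delta_l)^3$.
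Since $s\geqslant2$, summing \eqref{eq:step2} over $l\geqslant j$ gives $|f-f_j|(y)\leqslant C(e+m)\sigma_j^{k+2a}$.
This proves \eqref{eq:cone}.
\end{proof}

Let $\cS$ be the set of all the limits $f$, for all $i$ and $f_i$.
A limit started at step $i$ is also a limit started at step $i+1$, so $\cS$ is a vector space.
It contains the constants.
The polynomials $\Pi^k_qf$ are characterized by \eqref{eq:cone}, and are thus linear in $f$.

Taking $P=0$, we see that \eqref{eq:cone} is uniform in $q\in N$, and in $f$ ranging over a bounded subset of a finite-dimensional subspace of $\cS$.
This has two consequences.
First, each $f\in\cS$ extends continuously to $\overline M$, with $f(q)=\Pi_q^0f$.
Second, in such a subspace, $\Pi^k_qf$ depends continuously on $(q,f)$ wherever it is defined and the charts are continuous in $q$.
Indeed, it is bounded, and any limit point satisfies \eqref{eq:cone}.

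\begin{lemma}\label{lem:rich}
The space $\cS$ is dense in $\Hol(M)$, and it separates each $q\in N$ from any other point of $\overline M$.
For every $q\in N$ and every homogeneous $Q\in\cP$ of degree $k$, there exists $f\in\cS$ with $\Pi^l_qf=0$ for $l<k$ and $\Pi_q^kf=Q$.
\end{lemma}

\begin{proof}
If $f_i$ is a fixed function which is $O(\rho^{-s_0})$, then \eqref{eq:inside} with $P=0$ gives $f-f_i=O(\delta_i^{2s-3-2s_0})$ on compact sets.
Letting $i\to\infty$ and using Lemma \ref{lem:runge} proves the density.

Let $b\geqslant1$, $\delta=\delta_i$, $h=\delta^2$ and $P\in\cP$.
In the coordinates at $q$, set
\[
f^\circ=\chi\,P\,(1-iw/bh)^{-s-2},
\]
where $\chi$ is a fixed cut-off function equal to $1$ near $q$.
On $\mathcal U$, $|1-iw/bh|$ is comparable to $1+\|\zeta\|^2/bh$.
This gives $\|f^\circ-P\|_{q,\delta}\leqslant C(b^{-1/2}+\delta)|P|_\delta$.
By \eqref{eq:coord},
\[
|\db f^\circ|\leqslant C_b|P|_\delta\|\zeta\|^{2a}(1+\|\zeta\|^2/h)^{-s-1}\leqslant C_b\delta^{2a}|P|_\delta\min\{1,(h/\rho)^s\}.
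\]
Let $f_i=f^\circ-G\db f^\circ$, and let $f_P\in\cS$ be the resulting limit, which is linear in $P$.
By Lemma \ref{lem:G},
\[
\|f_i-P\|_{q,\delta}\leqslant(Cb^{-1/2}+C_b\delta^{2a})|P|_\delta.
\]
Choosing $b$, and then $i$ large, \eqref{eq:jet} gives $|\Pi_q^kf_P-P^k|_\delta\leqslant\frac14|P|_\delta$ whenever $\Pi^k_qf_P$ is defined.
In particular, if the three polynomials $\Pi^k_qf_P$ vanish, then $P=0$.
Counting dimensions, each map $P\mapsto\Pi^k_qf_P$, defined on the kernel of the previous ones, is onto the homogeneous polynomials of degree $k$.

Finally, take $P=1$ and let $i\to\infty$.
Then $|f_P(q)|\geqslant\frac34$.
If $y\in M$, then $f_i(y)\to0$, so $f_P(y)\to0$ by \eqref{eq:inside}.
If $y\in N\setminus\{q\}$, then $\|f_i\|_{y,\delta_i}\to0$, because $f^\circ$ is bounded and tends to $0$ uniformly near $y$.
Hence $f_P(y)\to0$, by \eqref{eq:jet} applied at $y$ with the zero polynomial.
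\end{proof}

\subsection{Holomorphic charts at the boundary}
Fix $q_0\in N$.
By Lemma \ref{lem:rich}, there is $F=(f^1,\dots,f^{n+1})\in\cS^{n+1}$, vanishing at $q_0$, such that
\[
\Pi^1_{q_0}f^j=z_j\quad(j\leqslant n),\qquad\Pi^1_{q_0}f^{n+1}=0,\qquad\Pi^2_{q_0}f^{n+1}=w.
\]
By continuity, for $q$ near $q_0$ there is an invertible complex affine map $\mathcal A_q$, continuous in $q$ and equal to the identity at $q_0$, such that $(Z_q,W_q)=\mathcal A_q\circ F$ vanishes at $q$ and satisfies
\[
\Pi_q^1Z_q=z,\qquad\Pi^1_qW_q=0,\qquad\Pi_q^2W_q=w+Q_q(z).
\]
Here $Q_q$ is a quadratic form.
Let $\mathcal V\subset\cS$ be any finite-dimensional space containing $1$ and the $f^j$.
We first remove the restriction to the approach region in \eqref{eq:cone}.

\begin{lemma}\label{lem:full}
Let $k\in\{1,2\}$.
If $f\in\mathcal V$ and $\Pi^k_qf$ is defined, then $|f-\Pi^k_qf|\leqslant Cd_q^{k+2a}$ in a neighbourhood of $q$ in $\overline M$.
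This is uniform for $q$ near $q_0$ and $f$ bounded in $\mathcal V$.
\end{lemma}

\begin{proof}
Let $y=(\rho_y,q')$ and $d=d_q(y)$.
Consider the segment $I=[0,2d^2]\times\{q'\}$.
It contains $y$, as well as the two points $y_j=(jd^2,q')$, $j=1,2$, which lie in $\mathcal C_q$.
In the coordinates at $q'$, we have $z=0$ and $w=i\rho$ on $I$.

If $k=1$, then \eqref{eq:cone} at $q'$ gives $f=f(q')+O(d^{1+2a})$ on $I$.
As $\Pi^1_qf$ is constant on $I$, the estimate at $y$ follows from the estimate at $y_1$.

If $k=2$, write $f=f(q')+c\cdot Z_{q'}+f'$, where $\Pi^2_{q'}f'$ is defined and $f'$ is bounded in $\mathcal V$.
The set $\{(d^2,q'')\mid d_N(q',q'')\leqslant d\}$ lies in $\mathcal C_q\cap\mathcal C_{q'}$.
On this set, $f$ and $f'$ are $O(d^2)$, while $Z_{q'}=z+O(d^{1+2a})$.
Comparing oscillations gives $|c|\leqslant Cd$.
By \eqref{eq:cone} at $q'$, the restriction of $f$ to $I$ is then an affine function of $\rho$, up to $O(d^{2+2a})$.
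The same holds for $f-\Pi^2_qf$, which is $O(d^{2+2a})$ at $y_1$ and $y_2$.
It is therefore $O(d^{2+2a})$ on all of $I$.
\end{proof}

Set $W_q'=W_q-Q_q(Z_q)$.
In the coordinates at $q$, Lemma \ref{lem:full} gives
\begin{equation}\label{eq:osc}
Z_q=z+O(\|\zeta\|^{1+2a}),\qquad W_q'=w+O(\|\zeta\|^{2+2a}).
\end{equation}
In particular, $d_q^2$ is comparable to $|Z_q|^2+|W'_q|$, so that
\begin{equation}\label{eq:dq}
d_q^2\leqslant C|F-F(q)|\quad\text{near }q.
\end{equation}

\begin{proposition}\label{prop:chart}
The map $F$ is a homeomorphism from a neighbourhood of $q_0$ in $\overline M$ onto one closed side of a hypersurface of class $\mathcal C^{1,a}$, and it is biholomorphic in the interior.
For every $f\in\cS$, the function $f\circ F^{-1}$ is of class $\mathcal C^{1,a}$ up to the boundary.
\end{proposition}

\begin{proof}
\emph{Injectivity.}
Let $y,y'$ be close to $q_0$, with $F(y)=F(y')$ and $\rho(y)\leqslant\rho(y')$.
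Let $q$ be the projection of $y$ to $N$.
In the coordinates at $q$, set $d=\|\zeta(y')\|\geqslant\|\zeta(y)\|$.
If $d=0$, then $y=y'$.
Otherwise, rescale the source and the target by $(z,w)\mapsto(z/d,w/d^2)$.
By \eqref{eq:osc}, $(Z_q,W'_q)$ becomes a map $\hat F$ which is $O(d^{2a})$-close to the identity on $\overline{\mathcal U}\cap\{\|\zeta\|\leqslant2\}$.
The two rescaled points are thus close to each other.
One lies on the axis $\{(0,i\varrho)\}$ and the other has norm $1$, so both are close to $o=(0,i)$.

On a fixed small ball centred at $o$, the map $\hat F$ has degree $1$ over the points close to $o$.
It is holomorphic for $J$, and the corresponding fibres are compact analytic sets.
They are finite, because $r$ is strictly plurisubharmonic.
Each point of such a fibre has positive local degree, so the fibre is a single point, and $y=y'$.
Thus $F$ is injective near $q_0$, and hence biholomorphic in the interior.

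\emph{The boundary.}
On $N$ we have $\im w=|z|^2$.
By \eqref{eq:osc} and \eqref{eq:dq}, for $q,q'\in N$ near $q_0$,
\[
|\im W_q(q')|\leqslant C|F(q')-F(q)|^{1+a}.
\]
As $\mathcal A_q$ is close to the identity, the chords of $F(N)$ near $0$ are almost parallel to the hyperplane $\{\im W=0\}$.
The projection of $F(N)$ to this hyperplane is therefore injective near $0$, and it is open by invariance of domain.
So $F(N)$ is locally the graph of a function $\Lambda(Z,\re W)$.
The last inequality says that $\Lambda$ has, at each point, an affine approximation with a uniform remainder of order $1+a$.
Hence $\Lambda\in\mathcal C^{1,a}$.

Near $0$, the image of the interior is open and closed in the complement of the graph.
By \eqref{eq:osc}, it contains points tending to $0$ tangentially to the half-line $\{(0,i\varrho)\mid\varrho>0\}$, and it contains no point $(0,-i\varrho)$ with $\varrho>0$ small.
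It is thus the upper side of the graph.

\emph{The functions of $\cS$.}
We may assume that $f\in\mathcal V$.
Write $f=f(q)+c\cdot Z_q+f'$, with $\Pi^2_qf'$ defined.
By Lemma \ref{lem:full} and \eqref{eq:osc},
\[
f'=c'W_q+O(|Z_q|^2+d_q^{2+2a})
\]
for some constant $c'$.
By \eqref{eq:dq}, $f\circ F^{-1}$ therefore agrees with a complex affine function up to $O(|\cdot-F(q)|^{1+a})$, uniformly in the boundary point $F(q)$.
Cauchy's estimates bound its second derivatives by $C\dist(\cdot,F(N))^{a-1}$.
The Hardy--Littlewood lemma then gives $f\circ F^{-1}\in\mathcal C^{1,a}$.
\end{proof}

We are now in a position to prove our main result.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Cover $N$ by finitely many charts given by Proposition \ref{prop:chart}.
Their components separate the pairs of distinct points in a neighbourhood of the diagonal of $N\times N$ in $\overline M\times\overline M$.
The remaining pairs of $N\times N$ form a compact set.
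By Lemma \ref{lem:rich}, finitely many further elements of $\cS$ separate all pairs close to this set.
Let $\mathbf F$ be the map formed by all these functions.
It is injective near $N$, and in each chart $F$, the map $\mathbf F\circ F^{-1}$ parametrizes a graph of class $\mathcal C^{1,a}$.
This proves (1).

For $f\in\cS$ and $q\in N$, Lemma \ref{lem:full} shows that $f|_N$ has horizontal differential $\Pi^1_q(f-f(q))$ at $q$.
This differential is linear in $z$, that is, complex linear for $J_H(q)$.
Since $\Pi^1_qZ_q=z$, we obtain (2).
For (3), take $(Z,W)=F$ with $q_0=q$.
Then $Q_{q_0}=0$, and the expansion of $\Lambda$ follows from \eqref{eq:osc} and from $\im w=|z|^2$ on $N$.

If $M$ is Stein, then by Lemma \ref{lem:rich}, $\cS$ separates all the points of $\overline M$ and gives local coordinates at each point of $M$.
The same compactness argument, applied to $\overline M\times\overline M$, yields a global embedding.
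\end{proof}

\section{Sharpness of the decay assumptions}\label{sec:sharp}

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item Let $\eps$ be non-increasing and non-integrable, with limit $0$.
There is an almost Hermitian $4$-manifold with an essential subset and $|R-R^0|+|\nabla J|=O(\eps(r))$, for which the conclusion of Theorem \ref{thm:A} is false.
\item Let $n\geqslant2$.
There is an almost Hermitian manifold with an essential subset and $|R-R^0|+|\nabla J|=O(e^{-r/2})$, whose end is given by \eqref{eq:model} with $J_H$ smooth and not integrable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $N$ be a circle bundle over the torus, with a contact form such that $d\theta=dx\wedge dy$.
By smoothing $\eps$, we find a non-decreasing function $\sigma(t)$, vanishing for $t\leqslant0$, with $|\sigma'|+|\sigma''|=O(\eps)$ and $\sigma\to+\infty$.
Define $(g,J)$ on $\R\times N$ by the unitary coframe
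\[
dt,\quad e^t\theta,\quad e^{(t+\sigma)/2}dx,\quad e^{(t-\sigma)/2}dy.
\]
For $t\leqslant0$, this is a complex hyperbolic cusp.
We close it by an elliptic curve, and modify $g$ near this curve.
The structure functions of the coframe differ from those of the model by constant multiples of $\sigma'$.
This gives the required decay, and $\{t\leqslant t_1\}$ is an essential subset for $t_1$ large.

In the region $\{t\geqslant T\}$, any loop on which $dx$ has a given non-zero period has length at least $ce^{(T+\sigma(T))/2}$.
On the other hand, every loop in a contact manifold is homotopic to a horizontal one.
If the conclusion of Theorem \ref{thm:A} held, each homotopy class of loops in the end would have a representative of length $O(e^{T/2})$ in this region.
This is a contradiction.

(2) On the standard contact sphere of dimension $2n+1\geqslant5$, let $J_H$ be a small, smooth, non-integrable perturbation of the standard structure, compatible with $d\theta$.
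Define $(g,J)$ by \eqref{eq:model} for $t\geqslant0$, and extend it over a ball.
In Darboux charts rescaled by the Heisenberg dilation of ratio $e^{-t/2}$, it differs from $(g_0,J_0)$ by $O(e^{-t/2})$ in every $\mathcal C^k$ norm.
This gives the decay, and $\{t\leqslant t_1\}$ is again an essential subset for $t_1$ large.
\end{proof}

\appendix
\section{Curvature computations}\label{app}

\begin{lemma}\label{lem:app}
In the setting of section \ref{sec:contact}, it holds on the level sets of $t$ that $d\lambda=\omega(\Theta\cdot,\Theta\cdot)+\Oi(\eps)$.
For $Y,Y'\in\ker\lambda$, it holds that
\[
\pi(d^\nabla\Theta)(Y,Y')=\tfrac12\big(\alpha(Y')J\Theta Y-\alpha(Y)J\Theta Y'\big)+O(\eps|Y||Y'|).
\]
\end{lemma}

\begin{proof}
Let $Y,Y'\perp X$.
We write $\equiv$ for equality up to terms which are linear in $\nabla J$ or $R-R^0$, and hence $\Oi(\eps)$.
We use $\nabla_Y(JX)\equiv JSY$, and the Codazzi equation $(\nabla_YS)Y'-(\nabla_{Y'}S)Y=R(Y,Y')X$.
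The definition of $R^0$ gives
\begin{gather*}
\alpha(R^0(Y,Y')X)=\tfrac12\omega(Y,Y'),\\
\pi R^0(Y,Y')X=\tfrac14\big(\alpha(Y')J\pi Y-\alpha(Y)J\pi Y'\big).
\end{gather*}
It follows that
\begin{align*}
d\alpha(Y,Y')&\equiv\omega(SY,Y')+\omega(Y,SY'),\\
d(\alpha\circ S)(Y,Y')&\equiv2\omega(SY,SY')+\tfrac12\omega(Y,Y').
\end{align*}
Set $\Xi=S+\frac12$ on $X^\perp$, so that $\Theta=\pi\Xi$.
Since $2\lambda=\alpha+\alpha\circ S$, we get
\[
d\lambda(Y,Y')\equiv\omega(\Xi Y,\Xi Y')=\omega(\Theta Y,\Theta Y').
\]

Next, $\Xi Y=\Theta Y+\alpha(\Xi Y)JX$ and $(d^\nabla\Xi)(Y,Y')=R(Y,Y')X$.
Hence
\[
\pi(d^\nabla\Theta)(Y,Y')\equiv\pi R^0(Y,Y')X-\alpha(\Xi Y')J\pi SY+\alpha(\Xi Y)J\pi SY'.
\]
On $\ker\lambda$ we have $\alpha\circ S=-\alpha$, so that $\alpha\circ\Xi=-\frac12\alpha$.
Substituting gives the second formula.
\end{proof}

\end{document}
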